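\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\title[Dynamical Mordell--Lang for projective surfaces]{The dynamical Mordell--Lang conjecture for endomorphisms of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the dynamical Mordell--Lang conjecture for every endomorphism of a projective surface in characteristic zero, and in particular for every endomorphism of $\PP^2$. It follows that the conjecture holds for curves in any product of projective curves and surfaces, under any coordinatewise endomorphism.
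\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of a quasi-projective variety $X$ over an algebraically closed field of characteristic zero. Let $V\subset X$ be closed and let $x\in X$. The dynamical Mordell--Lang conjecture \cite{GT} predicts that the \emph{return set} $\{n\ge0: f^n(x)\in V\}$ is a finite union of arithmetic progressions, where a single integer counts as a progression.

\subsection*{Previous results}
Benedetto, Ghioca, Kurlberg and Tucker \cite{BGKT} proved the conjecture for curves in $(\PP^1)^g$ over $\overline\Q$ when $f=(\varphi,\dots,\varphi)$ and every periodic critical point of $\varphi$ is exceptional. Their proof reduces to the surface $\PP^1\times\PP^1$. The strongest related results known to us are the following.
\begin{itemize}
\item After the partial results in \cite{BGHKST,XYZ}, Y.~Zhang \cite{Zh} proved the conjecture for coordinatewise endomorphisms of products of curves over $\C$, and for all $V$.
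\item Bell, Ghioca and Tucker \cite{BGT} proved it for \'etale maps.
\item Xie \cite{X1,X2} proved it for polynomial endomorphisms of $\mathbb A^2$.
\item Fakhruddin \cite{Fa} proved it for generic endomorphisms of $\PP^N$.
\item Ghioca and Xie \cite{GX} treated skew-linear maps. Height arguments give further cases for curves \cite{XY,YZ}.
\end{itemize}
To our knowledge the conjecture was open for endomorphisms of $\PP^2$, even over $\overline\Q$.

\subsection*{New results}
The ground field in the next two theorems is any algebraically closed field of characteristic zero.

\begin{theorem}\label{A}
Let $X$ be a projective variety of dimension at most $2$, possibly singular or reducible, and let $f:X\to X$ be any morphism. For every $x\in X$ and every closed $V\subset X$, the return set is a finite union of arithmetic progressions.
\end{theorem}

\begin{theorem}\label{B}
Let $X_1,\dots,X_g$ be projective varieties of dimension at most $2$, with arbitrary endomorphisms $f_i$, and let $f=f_1\times\dots\times f_g$. For every point $x$ and every curve $C$ in $X_1\times\dots\times X_g$, the return set is a finite union of arithmetic progressions.
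\end{theorem}

Theorem \ref{B} contains the main theorem of \cite{BGKT} and the curve case of \cite{Zh}. What is new is that the factors may be surfaces, with maps that need not split, be polynomial, or be \'etale. We do not treat higher-dimensional subvarieties of these products. Both theorems follow from the next one.

\begin{theorem}\label{C}
Let $f$ be a surjective endomorphism of an irreducible normal complex projective surface. Every Zariski dense $f$-orbit meets every curve in a finite set.
\end{theorem}

\subsection*{Method}
By Faltings' theorem, a counterexample gives a backward chain of curves of genus at most $1$. Suppose $f$ is polarized. The main new step (Section \ref{geom}) counts the tangencies of these curves with iterated preimages of a fixed curve. It shows that the forward images of every critical curve have bounded degree. After passing to a cover, this leaves only critical curves that are preperiodic or lie in fibres of invariant fibrations. In that situation we find a prime at which the orbit can be interpolated $p$-adically (Section \ref{padic}).

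Several ideas are borrowed. Pulling back the curve and applying a diophantine finiteness theorem goes back to \cite{BGKT}. Combining symmetric differentials with Jouanolou's theorem is Bogomolov's method \cite{Bo}. Tangencies are counted by lifting to three-space in \cite{ESZ}. Lemma \ref{positive} uses an argument of Ax \cite{Ax}. Lemma \ref{tests} combines the Chebotarev argument of \cite{BGHKST} with Zhang's product of an inertia element and a power of Frobenius \cite{Zh}; we prove it in full.

\section{Preliminaries}

Until Section \ref{end}, $X$ is an irreducible normal complex projective surface and $f$ is a surjective endomorphism. Such a map is finite and open. Curves are irreducible unless we say otherwise.

A curve $E$ is \emph{critical} if the ramification index $e_f(E)$ of $f$ along $E$ is at least $2$. A \emph{fibration} is a surjective morphism $\pi:X\to T$ with connected fibres onto a smooth projective curve. It is \emph{invariant} if $\pi f=h\pi$ for some $h:T\to T$. A curve is \emph{vertical} if it lies in a fibre of some invariant fibration.

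We call $f$ \emph{polarized} if $f^*H$ is numerically equivalent to $dH$ for a very ample $H$ and an integer $d\ge2$. We then write $\deg E=H\cdot E$. We have $\deg f=d^2$ and
\begin{equation}\label{deg}
d\deg E=\deg(f|_E)\deg f(E),\qquad \deg f^{-1}(E)\le d\deg E .
\end{equation}

Besides the standard theory of surfaces, we use the following results.
\begin{itemize}
\item[(F)] A curve of genus at least $2$ over a finitely generated field of characteristic zero has finitely many rational points \cite{FW}.
\item[(M)] Over a finitely generated field $K\subset\C$ there is a height on $\overline K$-points that obeys the rules of Weil's height machine. Over each finite extension of $K$, projective space has finitely many points of bounded height \cite{Mo}.
\item[(J)] A foliation on a smooth projective surface in characteristic zero with infinitely many invariant curves has a rational first integral \cite{Jo}. Hence the invariant curves of any foliation have bounded degree.
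\item[(C)] Let $A\subset\C$ be a normal finitely generated ring. Every element of the group of a connected finite \'etale Galois cover of $\operatorname{Spec}A$ is a Frobenius element at some maximal ideal \cite{Se}.
\item[(P)] Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with $p\ge3$. If $G\in\cO\langle z_1,z_2\rangle^2$ and $G(z)\equiv z\pmod p$, there is $\Theta\in\cO\langle z_1,z_2,t\rangle^2$ with $\Theta(z,n)=G^n(z)$ for all $n\ge0$ \cite{Po}.
\item[(T)] Three or more pairwise disjoint curves with proportional numerical classes on a smooth complex projective surface are supports of fibres of one fibration \cite{To}.
\end{itemize}

Write $x_n=f^n(x)$. Call $(X,f,x)$ a \emph{counterexample} if the orbit of $x$ is Zariski dense and some proper closed subset contains $x_n$ for infinitely many $n$.

\begin{lemma}\label{change}
\textup{(a)} If the $f$-orbit of $x$ is dense, so is the $f^r$-orbit of $x_s$ for all $r\ge1$ and $s\ge0$. Hence a counterexample for $f$ gives one for $f^r$.

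\textup{(b)} Let $\psi:X'\to X$ be a surjective morphism of surfaces with $\psi f'=f\psi$. Then $(X',f',x')$ is a counterexample if and only if $(X,f,\psi(x'))$ is one.
\end{lemma}

\begin{proof}
(a) Let $Z_s$ be the closure of the $f^r$-orbit of $x_s$. Some $Z_s$ equals $X$, by irreducibility. Since $f(Z_s)=Z_{s+1}$ and $Z_{s+r}\subset Z_s$, all of them do.

(b) Images and preimages under $\psi$ of proper closed subsets are proper closed subsets.
\end{proof}

Given a counterexample, choose a finitely generated field $K$ over which it is defined. If $f$ is polarized, we take $H$ to be defined over $K$ and let $\hgt$ be the associated height. Since $2f^*H-3H$ is ample, $\hgt(f(y))\ge\frac32\hgt(y)-O(1)$. So there is a constant $c_0$ with
\begin{equation}\label{height}
\hgt(y)\le\max\{\hgt(f(y)),c_0\}\qquad(y\in X(\overline K)).
\end{equation}

\begin{lemma}\label{tower}
In a counterexample there are distinct curves $C_0,C_1,\dots$ with $f(C_{m+1})=C_m$. Each contains infinitely many $x_n$, is defined over $K$, and has geometric genus at most $1$. If $f$ is polarized, then $D_m:=\deg C_m\to\infty$.
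\end{lemma}

\begin{proof}
The $x_n$ are distinct, so some curve $C_0$ contains infinitely many of them. Inductively, so does some component $C_{m+1}$ of $f^{-1}(C_m)$. Each $C_m$ is the closure of a set of $K$-points. It is therefore defined over $K$, and (F) bounds its genus. No $C_m$ is periodic, because the orbit is dense. Hence the $C_m$ are distinct.

Let $f$ be polarized. The curve $C_0$ has infinitely many $\overline K$-points of bounded height, for instance the preimages of the roots of unity under a nonconstant function. By \eqref{height}, every $C_m$ has infinitely many points of height at most $c_1$, with $c_1$ independent of $m$.

Fix $D$. A curve of degree at most $D$ is cut out, as a set, by forms of degree $D$. So it is determined by the linear span of its image under the $D$-th Veronese embedding. For $C_m$ this span is defined over $K$ and is spanned by points of bounded height. It is thus a $K$-point of bounded height on a Grassmannian. By (M), only finitely many $C_m$ have degree at most $D$.
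\end{proof}

Let $\Gamma_m$ be the normalization of $C_m$. We call its points \emph{places}, and their images in $X$ their \emph{centres}. Since the genus is at most $1$, we can fix a nonzero regular vector field $\partial$ on each $\Gamma_m$. The map $f^j$ induces $g_{m,j}:\Gamma_m\to\Gamma_{m-j}$. In the polarized case, \eqref{deg} and the Riemann--Hurwitz formula give
\begin{equation}\label{RH}
\deg g_{m,j}=d^j\frac{D_m}{D_{m-j}}\le d^{2j},\qquad
\sum_{P\in\Gamma_m}\bigl(e_{g_{m,j}}(P)-1\bigr)\le 2d^{2j}.
\end{equation}
In particular $d^{-1}\le D_m/D_{m-1}\le d$.

\section{Images of critical curves have bounded degree}\label{geom}

In this section $(X,f,x)$ is a polarized counterexample.

\begin{proposition}\label{bounded}
For every critical curve $R$, the degrees $\deg f^j(R)$ are bounded.
\end{proposition}

\subsection{Average numbers of places}
For a bounded real sequence $(a_m)$ defined for large $m$, let $\Lim a_m$ be the limit of its Ces\`aro means along a fixed nonprincipal ultrafilter. This functional is linear, positive and shift invariant, and it extends the ordinary limit.

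For a proper closed set $W\subset X$, put
\[
n_m(W)=\frac{\#\{P\in\Gamma_m\text{ centred in }W\}}{D_m},\qquad \nu(W)=\Lim n_m(W).
\]
For large $m$ these ratios are bounded, by B\'ezout's theorem. By \eqref{RH},
\begin{equation}\label{pull}
n_m(f^{-j}W)\le d^jn_{m-j}(W)\le n_m(f^{-j}W)+2d^{2j}/D_m .
\end{equation}
Hence $\nu(f^{-j}W)=d^j\nu(W)$.

Fix a finite morphism $\phi:X\to\PP^2$ with $\phi^*\cO(1)=\cO(H)$. Note that $\deg\phi(C_m)\to\infty$.

\begin{lemma}\label{points}
Every finite set $W$ has $\nu(W)=0$.
\end{lemma}

\begin{proof}
Let $a$ be a nonperiodic point. The sets $f^{-i}(a)$ are pairwise disjoint, and $\#f^{-i}(a)\le d^{2i}$. Fix $k\ge1$. Requiring a plane curve to have multiplicity at least $d^{k-i}$ at each point of $\phi(f^{-i}(a))$, for $1\le i\le k$, imposes at most $kd^{2k}$ linear conditions. So there is such a curve, possibly reducible, of degree $b=\lceil2\sqrt k\,d^k\rceil$. It does not contain $\phi(C_m)$ for large $m$. Therefore
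\[
\sum_{i=1}^k d^{k-i}n_m(f^{-i}(a))\le b .
\]
Applying $\Lim$ gives $kd^k\nu(a)\le b$. Letting $k\to\infty$ gives $\nu(a)=0$.

If $O$ is a periodic cycle, the points of $f^{-1}(O)\setminus O$ are nonperiodic. Thus $d\,\nu(O)=\nu(f^{-1}O)=\nu(O)$, and $\nu(O)=0$.
\end{proof}

Call a sequence of sets $S_m\subset\Gamma_m$ \emph{negligible} if $\#S_m/D_m$ is bounded and $\Lim(\#S_m/D_m)=0$. The places centred in a fixed finite set are negligible. For fixed $j$, so are the ramified places of $g_{m,j}$, and so are images and preimages of negligible sets under $g_{m,j}$.

\subsection{Tangencies are rare}
For a curve $E$ and a place $P$, let $i_P(E)$ be the least order at $P$ of a local function on $X$ that vanishes on $E$. Say that $P$ is \emph{tangent} to $E$ if $i_P(E)\ge2$. For a finite union $E$ of curves, put
\[
\tau(E)=\Lim\frac{\#\{P\in\Gamma_m\text{ tangent to a component of }E\}}{D_m}.
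\]

Fix $j$ and a curve $E'$. Away from finitely many points of $E'$, a local equation of $f^j(E')$ pulls back to a unit times the $e_{f^j}(E')$-th power of a local equation of $E'$. So, outside a negligible set of places $P$ centred on $E'$,
\begin{equation}\label{contact}
i_{g_{m,j}(P)}\bigl(f^j(E')\bigr)=e_{f^j}(E')\,i_P(E').
\end{equation}

\begin{lemma}\label{tangent}
Let $E$ be a nonperiodic curve such that no component of $f^{-i}(E)$ is critical for any $i\ge1$. Then $\tau(E)=0$.
\end{lemma}

\begin{proof}
The sets $E_i=f^{-i}(E)$ have no components in common. By \eqref{RH} and \eqref{contact}, $\tau(E_i)=d^i\tau(E)$.

Fix $k\ge1$, and put $\mu_i=d^{k-i}$ for $1\le i\le k$. Choose affine coordinates $(u,v)$ on $\PP^2$ so that no component of $\phi(E_1),\dots,\phi(E_k)$ is the line at infinity or a line $u=\text{const}$.

\emph{An auxiliary polynomial.}
Lift each of these components $\{G=0\}$ to $\mathbb A^3$, with coordinates $(u,v,s)$, by setting $s=dv/du$. The lift is a component of $\{G=G_u+sG_v=0\}$, so its degree is at most $(\deg G)^2$. By \eqref{deg}, the lifts coming from $E_i$ have total degree at most $d^{2i}(\deg E)^2$.

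We seek a nonzero polynomial $Q(u,v,s)$ of degree at most $b$ such that, for each $i$, the partial derivatives $\partial_v^\alpha\partial_s^\beta Q$ with $\alpha+\beta<\mu_i$ vanish on the lifts coming from $E_i$. For a polynomial of degree at most $b$, vanishing on a curve of degree $\Delta$ imposes at most $b\Delta+1\le2b\Delta$ conditions. So the total number of conditions is at most
\[
2b\sum_{i=1}^k\mu_i^2d^{2i}(\deg E)^2=2bk\,d^{2k}(\deg E)^2 .
\]
There are more than $b^3/6$ coefficients. Hence $Q$ exists for $b=\lceil4\sqrt k\,d^k\deg E\rceil$.

On $\Gamma_m$ consider the rational function
\[
\Psi_m=(\partial u)^b\,Q(u,v,\partial v/\partial u).
\]

\emph{The function $\Psi_m$ is nonzero for large $m$.}
It suffices to show that the plane curves on which $Q(u,v,dv/du)=0$ have bounded degree. The lift of such a curve lies on a component $\Sigma$ of $\{Q=0\}$. If $\Sigma$ does not dominate the $(u,v)$-plane, it accounts for at most one curve. Otherwise $dv-s\,du$ defines a foliation on a smooth projective model of $\Sigma$. All but finitely many of the lifts on $\Sigma$ are invariant curves of this foliation, and (J) applies.

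\emph{Poles.}
Suppose that a place meets the line at infinity with multiplicity $r\ge1$. There $u,v$ have poles of order at most $r$, and $\partial u,\partial v$ have poles of order at most $2r$. At all other places these four functions are regular. So $\Psi_m$ has at most $3bD_m$ poles, counted with multiplicity.

\emph{Zeros.}
Let $P$ be tangent to a component $E'$ of $E_i$. After discarding a negligible set, we may assume that the centre of $P$ lies on only one of $E_1,\dots,E_k$. We may also assume that near the image of this centre, $\phi(E')$ is the graph of a holomorphic function $v=\xi(u)$. Then $w=v-\xi(u)$ has order at least $2$ at $P$. So $\partial w=\partial v-\xi'(u)\partial u$ vanishes at $P$. Expanding $Q$ in $(v,s)$ around $(\xi(u),\xi'(u))$ gives
\[
\Psi_m=\sum_{\mu_i\le\alpha+\beta\le b}q_{\alpha\beta}(u)\,w^\alpha(\partial w)^\beta(\partial u)^{b-\beta},
\]
with $q_{\alpha\beta}$ holomorphic. Hence $\ord_P\Psi_m\ge\mu_i$.

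Comparing zeros with poles and applying $\Lim$, we get
\[
kd^k\tau(E)=\sum_{i=1}^k\mu_i\tau(E_i)\le3b .
\]
Since $b=O(\sqrt k\,d^k)$, letting $k\to\infty$ proves the lemma.
\end{proof}

\subsection{Intersections are frequent}

\begin{lemma}\label{positive}
Let $R$ be a curve with $\deg f^j(R)$ unbounded. There are $k\ge0$ and $c>0$ such that $\sum_{i=0}^kn_m(f^{-i}R)\ge c$ for all large $m$.
\end{lemma}

\begin{proof}
Let $\cE$ be the set of components of all the $f^{-i}(R)$. It is infinite, because $R$ is not periodic. If the lemma fails, a diagonal argument gives an infinite set $I$ of indices along which $n_m(E)\to0$ for every $E\in\cE$.

\emph{A differential field.}
Fix a nonprincipal ultrafilter $\mathcal U$ on $I$, and let $L$ be the ultraproduct of the fields $\C(\Gamma_m)$. The vector fields give a derivation $\partial$ of $L$. Its field of constants is the ultrapower $\mathbf C$ of $\C$, which is algebraically closed. Put
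\[
L_0=\{(w_m)\in L:\ \lim\nolimits_{\mathcal U}\deg(w_m)/D_m=0\},
\]
where the degree of a function is its number of poles. This is a subfield containing $\mathbf C$. It is stable under $\partial$, because $\deg\partial w\le2\deg w$. It is algebraically closed in $L$, because the degree of a root of a monic polynomial is at most the sum of the degrees of the coefficients.

Restriction to the $C_m$ embeds $F=\C(X)$ in $L$. The map $F\otimes_\C\mathbf C\to L$ is injective, since a nontrivial relation would make infinitely many $C_m$ components of members of one linear system. Moreover $F\not\subset L_0$, since affine coordinates on $\PP^2$ satisfy $\deg u+\deg v\ge D_m$ on $\Gamma_m$. So the natural $L$-linear map
\[
\Lambda:\Omega_{F/\C}\otimes_FL\longrightarrow\Omega_{L/L_0}
\]
is nonzero. Its source has dimension $2$.

\emph{Logarithmic forms.}
Let $S\to X$ be a resolution, and identify the curves of $\cE$ with their strict transforms. Let $V$ be the space of closed rational $1$-forms on $S$ that are locally a holomorphic form plus a finite sum $\sum_{E\in\cE}c_E\,dt_E/t_E$. Here $t_E$ is a local equation of $E$ and $c_E\in\C$. A divisor with zero Chern class is the residue of such a form: take the logarithmic derivative of its canonical section with respect to a flat connection. So the image of the residue map $V\to\bigoplus_{\cE}\C$ has finite codimension.

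For $\omega\in V$, the function $\omega(\partial)$ on $\Gamma_m$ has only simple poles, and these are centred on the polar curves of $\omega$. Thus $\omega(\partial)\in L_0$. Since $\partial L_0\subset L_0$, the Lie derivative $\mathcal L(a\,db)=\partial a\,db+a\,d(\partial b)$ is well defined on $\Omega_{L/L_0}$. As $\omega$ is closed, Cartan's formula gives $\mathcal L\Lambda(\omega)=d(\omega(\partial))=0$.

Vectors killed by $\mathcal L$ that are independent over $\mathbf C$ are independent over $L$. To see this, apply $\mathcal L$ to a shortest relation with one coefficient equal to $1$. It follows that the kernel $V_0$ of $\Lambda$ on $V\otimes_\C\mathbf C$ has codimension at most $2$. Hence all but finitely many $E\in\cE$ occur with nonzero residue in some element of $V_0$.

\emph{An invariant foliation.}
We have $\dim_L\ker\Lambda\le1$, and $F\otimes_\C\mathbf C\to L$ is injective. So any two elements of $V_0$ have zero wedge product on $S_{\mathbf C}$. The nonzero elements therefore define a single foliation $\cF$ on $S_{\mathbf C}$. A curve along which a logarithmic form has nonzero residue is invariant for its foliation. Thus all but finitely many $E\in\cE$ are $\cF$-invariant.

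For all but finitely many $E\in\cE$, both $E$ and $f(E)$ are $\cF$-invariant and $E$ is not critical. So $\cF$ and $f^*\cF$ have infinitely many common invariant curves, which forces $f^*\cF=\cF$. Consequently $f$ maps invariant curves to invariant curves, and every $f^j(R)$ is invariant. This contradicts (J).
\end{proof}

\subsection{Proof of Proposition \ref{bounded}}
Suppose that $\deg f^j(R)$ is unbounded, so that $R$ is not preperiodic. If $f^a(E)=f^b(R)$, say that the curve $E$ has \emph{level} $b-a$. This is well defined. Replace $R$ by a critical curve of least level, and measure levels from the new $R$. The degrees of its images are still unbounded, and now no critical curve has negative level.

Let $Z$ be the union of the curves $E$ of level $0$ such that $f^i(E)$ is critical for some $i\ge0$. There are finitely many of them, and $R\subset Z$. For every large $j$, put $B_j=f^j(R)$. Then
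\[
f^{-j}(B_j)=Z\cup Z_j',
\]
where $f^j$ is ramified along each component of $Z$ and unramified along each component of $Z_j'$. The components of $Z'_j$ have level $0$, so Lemma \ref{tangent} gives $\tau(Z_j')=0$.

Let $e_*$ be the product of the ramification indices of all critical curves of $f$. The orbit of a component of $Z$ passes through each critical curve at most once. So \eqref{deg} gives
\begin{equation}\label{M}
M_j:=\sum_{E\subset Z}e_{f^j}(E)\deg(f^j|_E)\le\frac{e_*\,d^j\deg Z}{\deg B_j}.
\end{equation}
For all but finitely many $z\in B_j$, the number $M_j$ is the sum of the local degrees of $f^j$ at the points of $Z\cap f^{-j}(z)$.

Fix a large $j$ and put $r_m=D_m/D_{m-j}$. Consider the fibres of $g_{m,j}$ that contain a place centred on $Z$. After discarding a negligible set of places, each such fibre has the following properties.
\begin{itemize}
\item It consists of exactly $d^jr_m$ places.
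\item At most $M_j$ of them are centred on $Z$. Indeed, a general nearby fibre has one place near each of them, and these nearby places have distinct centres with the same image under $f^j$.
\item Its other places are tangent to $Z_j'$. Indeed, by \eqref{contact} for a component of $Z$, the image place is tangent to $B_j$. Now apply \eqref{contact} to the components of $Z_j'$.
\end{itemize}
Count the places in these fibres, divide by $D_m$, and apply $\Lim$. This gives
\begin{equation}\label{upper}
\frac{d^j}{M_j}\,\Lim\bigl(r_m\,n_m(Z)\bigr)\le\nu(Z)+\tau(Z_j')=\nu(Z).
\end{equation}

We next bound $\Lim(r_mn_m(Z))$ below, independently of $j$. Since $D_m\ge1$, the partial sums of $\log r_m$ are bounded below. Hence $\Lim r_m\ge1+\Lim\log r_m\ge1$. Also $r_m\le d^{2i}r_{m-i}$. With $k$ and $c$ from Lemma \ref{positive}, inequality \eqref{pull} gives, for large $m$,
\[
c\,r_m\le\sum_{i=0}^kd^i\,r_m\,n_{m-i}(Z)\le\sum_{i=0}^kd^{3i}\,r_{m-i}\,n_{m-i}(Z).
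\]
Therefore $\Lim(r_mn_m(Z))\ge c':=c/\sum_{i=0}^kd^{3i}$. By \eqref{M} and \eqref{upper},
\[
\deg B_j\le e_*\,\nu(Z)\deg Z/c'
\]
for all large $j$. This is a contradiction. \qed

\section{A $p$-adic criterion}\label{padic}

\begin{proposition}\label{criterion}
There is no counterexample in which one of the following holds:
\begin{enumerate}
\item[(i)] all critical curves lie in a proper closed set $Z$ with $f^{-1}(Z)=Z$;
\item[(ii)] every critical curve is vertical;
\item[(iii)] $f$ is polarized, and every critical curve is vertical or preperiodic.
\end{enumerate}
\end{proposition}

Fix a counterexample. We spread out the finitely many objects under discussion over a finitely generated ring $A\subset\C$ that is smooth over $\Z[1/2]$. ``For large $A$'' means for every such ring containing a suitable fixed one. For large $A$, any finitely many inclusions among closed sets, their intersections, images and preimages remain true in all fibres.

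Let $\m$ be a maximal ideal of $A$, with finite residue field $\kappa$. Bars denote reduction. The orbit of $\bar x$ ends in a cycle $\Omega_\m\subset X(\kappa)$.

The map $A\to\kappa$ lifts to an \emph{embedding} of $A$ in the ring of Witt vectors $\cO=W(\kappa)$. To construct it, send \'etale coordinates at $\m$ to algebraically independent lifts of their residues, and apply Hensel's lemma.

A \emph{test} consists of a map $\pi:X\to Y$ with $\pi f=h\pi$ and a point $a\in Y$, of one of two kinds:
\begin{itemize}
\item $\pi$ is the identity and $a$ is preperiodic;
\item $\pi$ is an invariant fibration, and $a$ is preperiodic or critical for $h$.
\end{itemize}
We say that $\m$ \emph{passes} the test if $\bar a\notin\pi(\Omega_\m)$.

\begin{lemma}\label{tests}
Given finitely many tests, for large $A$ some $\m$ passes all of them.
\end{lemma}

\begin{proof}
Make a finite list of triples $(Y,h,a)$ as follows. Include the nonperiodic test points. For each periodic test point, with cycle $O$, include the points of $h^{-1}(O)\setminus O$. Each listed point is either
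\begin{enumerate}
\item[(a)] preperiodic but not periodic, or
\item[(b)] a nonpreperiodic critical point of a self-map of $\PP^1$.
\end{enumerate}
Assume that all of them are defined over $A$, and let $K=\operatorname{Frac}A$.

\emph{Step 1. There are $\sigma\in\Gal(\overline K/K)$ and $N$ such that $\sigma$ has no fixed point in any listed $h^{-N}(a)$.}

Choose an auxiliary maximal ideal modulo which the points of type (a) remain nonperiodic, and whose residue characteristic $p$ exceeds every $\deg h$. Embed $A$ in the corresponding $\cO$. Let $L=\operatorname{Frac}\cO$, with valuation normalized by $v(p)=1$. In $\Gal(\overline L/L)$ choose a Frobenius lift $\varphi$, and an inertia element $\iota$ that topologically generates tame inertia.

If $\iota$ fixes $y\in\overline L^{\,*}$, then $v(y)\in\Z[1/p]$. Indeed, write $p^sv(y)=l/n$ in lowest terms with $p\nmid n$. Then $\iota$ multiplies the unit $y^{p^s}/p^{l/n}$ by a primitive $n$-th root of unity and fixes its residue, so $n=1$.

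Suppose that $a$ has type (b) and that $\bar a$ is periodic, of period $r$. Then $G=h^r$ preserves the residue disc $U\subset\PP^1(\overline L)$ of $a$. The local degree $e$ of $\bar G$ at $\bar a$ is at least $2$. It is prime to $p$, being a product of integers smaller than $p$. The map $G$ is a contraction on the $L$-points of $U$, so it has a fixed point there, different from $a$. In an integral coordinate centred at this fixed point,
\[
G(z)=\sum_{i\ge1}c_iz^i\in\cO[[z]],\qquad v(c_i)\ge1\ \ (i<e),\qquad v(c_e)=0 .
\]
So $v(G(z))\ge\min\{1+v(z),e\,v(z)\}$ on $U$, and $v(G(z))=e\,v(z)$ if $v(z)<1/e$.

Let $a=y_0,y_1,\dots$ be a backward $G$-orbit in $U$. These estimates show that $0<v(y_n)<\infty$, that $v(y_n)\to0$, and that eventually $v(y_{n+1})=v(y_n)/e$. So $v(y_n)\notin\Z[1/p]$ for large $n$, and $\iota$ does not fix $y_n$. By K\"onig's lemma, there is $N_0$ such that $\iota$ has no fixed point in the finite set $U\cap G^{-N_0}(a)$.

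Choose $t\ge1$ such that $\varphi^t$ fixes all these finite sets pointwise, and put $\sigma=\iota\varphi^t$. Suppose that a listed $a$ has an infinite backward $h$-orbit $(y_n)$ fixed by $\sigma$. All the $\bar y_n$ are defined over one finite field, so they are all periodic. Hence $a$ has type (b) and $\bar a$ is periodic. Since $\bar h$ is injective on periodic points, $y_{rN_0}\in U\cap G^{-N_0}(a)$. On this set $\sigma$ acts as $\iota$, a contradiction. K\"onig's lemma now gives $N$. Finally, restrict $\sigma$ to $\overline K$.

\emph{Step 2.}
Localize $A$ so that the reduced schemes $h^{-N}(a)$ are finite \'etale over $A$. The point $\pi(x)$ is not preperiodic for any test. So we may also arrange, for each periodic test cycle $O$, that the points $h^n(\pi(x))$ with $n\le N$ avoid $O$ in every fibre. By (C) and Step 1, there is an $\m$ with $\bar a\notin h^N(Y(\kappa))$ for every listed $a$.

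Since $\pi(\Omega_\m)\subset h^N(Y(\kappa))$, this $\m$ passes the tests with nonperiodic $a$. Suppose that the orbit of $\pi(\bar x)$ entered some $\bar O$, first at time $n$. Then $n>N$, and $h^{n-1}(\pi(\bar x))$ would be the reduction of a listed point. This is impossible, so $\m$ passes the remaining tests too.
\end{proof}

\begin{lemma}\label{percrit}
Suppose that $f$ is polarized. Let $Z$ be the union of a periodic cycle of curves, one of which is critical. For some $m$, the finite set $C_m\cap Z$ consists of preperiodic points.
\end{lemma}

\begin{proof}
Let $r$ be the period and let $E$ be a component of $Z$, so that $e_{f^r}(E)\ge2$. Enlarge $K$ so that $E$ is defined over it. The finite sets $\Pi_n$ of places of $\Gamma_{rn}$ centred on $E$ form an inverse system. We first show that its inverse limit $\Pi$ is finite.

There is $\epsilon>0$ with the following property. If a local function vanishes to order at least $N$ along $E$, then it has order at least $\epsilon N$ at any place centred at a point of $E$ where the function is regular. Indeed, Mumford's numerical pullback of $E$ to a resolution is effective, and its support is the full preimage of $E$. Since this pullback preserves effectivity, we can take $\epsilon$ to be its least nonzero coefficient.

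Let $(P_n)\in\Pi$. Choose a local function $w$ at the centre of $P_0$ that vanishes on $E$ but not on $C_0$. Then
\[
e(P_n/P_0)\,\ord_{P_0}w=\ord_{P_n}(w\circ f^{rn})\ge\epsilon\,2^n .
\]
Each step $P_{i+1}/P_i$ has ramification index at most $d^{2r}$. So at least $\eta n-O(1)$ of the first $n$ steps are ramified, where $\eta=\log2/\log d^{2r}$. By \eqref{RH}, at most $2d^{2r}$ places ramify at each step. Distinct elements of $\Pi$ differ at all large indices. Therefore $\#\Pi\le2d^{2r}/\eta$.

The group $\Gal(\overline K/K)$ permutes the finite set $\Pi$. So, for each $(P_n)\in\Pi$, the centres of all the $P_n$ are defined over one finite extension of $K$. They have bounded height by \eqref{height}. By (M) they form a finite set, and so the centre of $P_0$ is periodic.

For large $n$, the images of $\Pi_n$ and of $\Pi$ in $\Pi_0$ coincide. So $C_{rn}\cap E$ consists of preperiodic points. Choose $n$ large enough for every component $E$.
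\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Call a closed set $W\subset X$ \emph{avoidable} if there are finitely many tests such that, for large $A$, every $\m$ passing them satisfies $\Omega_\m\cap\overline W=\emptyset$. Finite unions and closed subsets of avoidable sets are avoidable, and so are preperiodic points. Since $f$ permutes $\Omega_\m$, a set $W$ is avoidable whenever $f(W)$ or $f^{-1}(W)$ is. We will show that $\Sing X$ and all critical curves are avoidable.

\emph{A set $Z$ as in \textup{(i)} is avoidable.}
We have $x\notin Z$, since the orbit is dense. For large $A$ we have $\bar x\notin\overline Z$ and $f^{-1}(\overline Z)=\overline Z$. So the reduced orbit never meets $\overline Z$.

\emph{A vertical critical curve $R$ is avoidable.}
Let $R\subset\pi^{-1}(t)$. If $t$ is preperiodic or critical for $h$, use the test $(\pi,t)$. Suppose it is neither. Let $m(E)$ denote the multiplicity of a fibre component $E$ in its fibre. Then
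\[
m(E)\,e_h(\pi(E))=e_f(E)\,m(f(E)).
\]
In particular, the fibre over $t$ has a multiple component. The map $f$ sends each fibre onto a fibre, because it is open and closed and the fibres are connected. So having a multiple component passes from the fibre over a point to the fibres over its noncritical preimages.

Only finitely many fibres, say $N$, have a multiple component, and $t$ is not periodic. So every backward chain $t=t_0,t_1,\dots,t_N$ contains a critical point of $h$. Hence each fibre over $h^{-N}(t)$ is avoidable, and therefore so is $\pi^{-1}(t)$.

\emph{If $f$ is polarized, a periodic critical curve is avoidable.}
Take $Z$ and $m$ as in Lemma \ref{percrit}. The cycle $\Omega_\m$ always meets $\overline{C_m}$, because $C_m$ contains infinitely many $x_n$. If $\Omega_\m$ meets $\overline Z$, then it lies in $\overline Z$. It then meets the reduction of $C_m\cap Z$, which is an avoidable set.

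\emph{The singular points and the remaining critical curves are avoidable.}
Let $W_1$ be the union of the critical curves treated so far. The remaining ones occur only in case (iii), and they are preperiodic but not periodic. Let $B$ be the union of these curves and all their forward images, and put $\Sigma=\Sing X\cup\Sing B$. This set is finite. We claim that $f(\Sigma\setminus W_1)\subset\Sigma$.

Suppose that $y\notin W_1$ and $f(y)\notin\Sigma$. Choose analytic coordinates $(u,v)$ at $f(y)$ with $B\subset\{v=0\}$ locally. By purity of the branch locus, the germ of $f$ at $y$ is a normal finite cover that is \'etale over $v\ne0$. It is therefore isomorphic to $(u,w)\mapsto(u,w^e)$. So $X$ is smooth at $y$, and $B\subset f^{-1}(B)\subset\{w=0\}$ near $y$. Thus $y\notin\Sigma$, which proves the claim.

It follows that each point of $\Sigma$ is preperiodic or has an iterate in $W_1$. So $\Sigma$ is avoidable. Let $B'$ be the union of the periodic components of $B$, and let $R$ be one of the remaining critical curves. If $\Omega_\m$ meets $\overline R$, then it lies in $\overline{B'}$. It then meets the reduction of $R\cap B'\subset\Sigma$. Hence $R$ is avoidable.

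\emph{Interpolation.}
We finish as in \cite{BGT}. Let $U$ be the complement of $\Sing X$ and the critical curves. Then $U$ is smooth and $f$ is \'etale on $U\cap f^{-1}(U)$, and both facts persist over large $A$. By Lemma \ref{tests}, there is an $\m$ with $\Omega_\m\subset U(\kappa)$. Embed $A$ in the corresponding $\cO$.

Choose coordinates on the residue polydisc of a point of $\Omega_\m$. There $f^{\#\Omega_\m}$ is given by $G\in\cO[[z_1,z_2]]^2$, with $G(0)\equiv0$ and $G'(0)$ invertible modulo $p$. The rescaled map $G(pz)/p$ lies in $\cO\langle z_1,z_2\rangle^2$ and reduces to an affine automorphism over $\kappa$. So there is $r\ge1$ such that $f^r$ is congruent to the identity modulo $p$ on each of these rescaled polydiscs.

Choose $s$ such that $\bar x_s\in\Omega_\m$ and $x_{s+rn}\in C_0$ for infinitely many $n$. Let $w\ne0$ be a function, regular near $\bar x_s$ on the model of $X$, that vanishes on $C_0$. By (P), $n\mapsto w(x_{s+rn})$ is given by an element of $\cO\langle t\rangle$. It has infinitely many zeros, so it vanishes identically by Strassman's theorem. Thus the $f^r$-orbit of $x_s$ is not dense, contradicting Lemma \ref{change}(a).
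\end{proof}

\section{The polarized case}\label{pol}

\begin{lemma}\label{family}
Let $f$ be polarized, and let $R$ be a nonpreperiodic curve with $\deg f^j(R)$ bounded. Then there are $r\ge1$, a normal projective surface $X'$ with a polarized endomorphism $f'$, a surjective morphism $\psi:X'\to X$ with $\psi f'=f^r\psi$, and an $f'$-invariant fibration $\pi:X'\to T$. Infinitely many of the curves $f^j(R)$ are images of fibres of $\pi$.
\end{lemma}

\begin{proof}
Let $D$ bound the degrees. In the Chow variety, write $B_w$ for the integral curve with parameter $w$, and let $w_j$ be the parameter of $f^j(R)$. The closures of $\{w_j:j\ge n\}$ stabilize to a set $W$ of positive dimension.

The rule $B_{h(w)}=f(B_w)$ defines a partial self-map $h$ of $W$ with constructible graph. Its domain and image contain $w_j$ for all large $j$, so both are dense. In characteristic zero, $h$ is generically a rational map on each component. A component of maximal dimension can only be dominated by a component of maximal dimension, so $h$ permutes these components. Let $W_0$ be one of them. Replacing $h$ by an iterate, we obtain a dominant rational self-map $h$ of $W_0$ with $f^r(B_w)=B_{h(w)}$ for general $w$. Since $\deg B_w$ is constant on $W_0$, \eqref{deg} shows that, for each $n$, the map $f^{rn}$ has degree $d^{rn}$ on a general $B_w$.

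We claim that $\dim W_0=1$. Choose $n$ with $d^{rn}>D^2$. For a general pair $(y,w)$ with $y\in B_w$, the curve $B_w$ contains $d^{rn}$ points of the finite set $f^{-rn}(f^{rn}(y))$. If $\dim W_0\ge2$, then a general $y$ lies on infinitely many such curves. Two of them would share $d^{rn}>D^2$ points, contrary to B\'ezout's theorem.

Let $T$ be the smooth projective model of $W_0$. Let $X'$ be the normalization of the closure of the generic curve $B_w$ in $X\times T$. Let $\psi$ and $\pi$ be the projections, and let $f'$ be induced by $f^r\times h$. Then $\deg f'=d^{2r}$, and $f'$ has degree $d^r$ on a general fibre of $\pi$. So $\deg h=d^r$. Hence $f'$ is polarized by a multiple of the ample class $\psi^*H+\pi^*(\text{point})$.
\end{proof}

Every critical curve of a coordinatewise map on a product of two smooth curves is vertical. So Proposition \ref{criterion}(ii) and Lemma \ref{change}(b) give the following statement.
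\begin{itemize}
\item[$(*)$] No counterexample has a surjective equivariant morphism to a product of two smooth curves with a coordinatewise map.
\end{itemize}

\begin{proposition}\label{nopol}
There is no polarized counterexample.
\end{proposition}

\begin{proof}
By Proposition \ref{criterion}(iii), any polarized counterexample has a critical curve that is neither preperiodic nor vertical. By Proposition \ref{bounded}, Lemma \ref{family} applies to this curve. By Lemma \ref{change}, we obtain a polarized counterexample $(X',f',x')$ with an invariant fibration $\pi:X'\to T$.

Apply the same argument to $X'$. The new critical curve $R'$ is not vertical, so it and all its forward images dominate $T$. We obtain a counterexample on a surface $X''$, a map $\psi':X''\to X'$, and an invariant fibration $\pi':X''\to T'$. Infinitely many fibres of $\pi'$ dominate $T$ under $\pi\psi'$. So $(\pi\psi',\pi'):X''\to T\times T'$ is surjective and equivariant, contradicting $(*)$.
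\end{proof}

\section{Proof of Theorem \ref{C}}

Let $N=N^1(X)_{\mathbb R}$. Its intersection form has signature $(1,\dim N-1)$. A \emph{fibre class} is a positive multiple of the class of a fibre of a fibration. The following lemma is standard.

\begin{lemma}\label{nef}
Let $\theta\in N$ be nef and nonzero, with $\theta^2=0$. If $\theta$ is not a fibre class, then $\theta\cdot K_X\ge0$, and only finitely many curves are orthogonal to $\theta$.
\end{lemma}

\begin{proof}
Pull $\theta$ back to a resolution. A fibration with this fibre class contracts the exceptional curves, and so descends to $X$. We may therefore assume that $X$ is smooth.

The negative curves orthogonal to $\theta$ give nonzero vectors with pairwise nonnegative products in the negative definite space $\theta^\perp/\mathbb R\theta$. So there are finitely many of them. The other curves orthogonal to $\theta$ are proportional to $\theta$, and hence pairwise disjoint. By (T), there are at most two.

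Suppose that $\theta\cdot K_X<0$. Contract $(-1)$-curves orthogonal to $\theta$ until none remain. By the cone theorem, $\theta=a\ell+\theta'$, where $a>0$, the class $\theta'$ is pseudoeffective, and the curve $\ell$ spans a $K_X$-negative extremal ray. Since $\theta$ is nef and $\theta^2=0$, we get $\theta\cdot\ell=0$. So $\ell^2\le0$ and $\ell$ is not a $(-1)$-curve. Thus $\ell$ is a fibre of a ruling. By the Hodge index theorem $\theta$ is proportional to $\ell$, a contradiction.
\end{proof}

Let $(X,f,x)$ be a counterexample, and put $q=\deg f$. By Proposition \ref{criterion}(i), $f$ has a critical curve, so $q\ge2$. The map $u=f^*/\sqrt q$ is an isometry of $N$ that preserves the nef cone. Let $\mathcal R=K_X-f^*K_X$ be the ramification divisor. If $f^*\theta=\mu\theta$, then
\begin{equation}\label{ram}
\theta\cdot\mathcal R=(1-q/\mu)\,\theta\cdot K_X .
\end{equation}

\emph{Claim. Let $\theta\ne0$ be nef, with $\theta^2=0$ and $f^*\theta=\mu\theta$ for some $0<\mu\le q$. Then $\theta$ is a fibre class of an invariant fibration, and $\mu\ge1$.}

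Suppose that $\theta$ is not a fibre class. Lemma \ref{nef} and \eqref{ram} give $\theta\cdot\mathcal R\le0$, so all critical curves are orthogonal to $\theta$. The union $Z$ of the finitely many curves orthogonal to $\theta$ satisfies $f^{-1}(Z)=Z$. This contradicts Proposition \ref{criterion}(i). So $\theta$ is a fibre class. For a fibre $F$ we have $\theta\cdot f_*F=0$, so $f$ maps fibres into fibres and the fibration is invariant. Finally, $\mu$ is the degree of the induced map on the base. This proves the claim.

Let $\lambda\ge\sqrt q$ be the spectral radius of $f^*$. Apply the Perron--Frobenius theorem for cones to $u$ and $u^{-1}$. This gives nonzero nef eigenvectors $\theta_+$ and $\theta_-$ of $f^*$, with eigenvalues $\lambda$ and $q/\lambda$.

\emph{Case 1: $\lambda>\sqrt q$.}
Then $\theta_\pm^2=0$. The claim for $\theta_-$ gives $\lambda\le q$, so the claim applies to $\theta_+$ as well. The two classes are not proportional. Hence the two invariant fibrations define a surjection onto a product of curves, contradicting $(*)$.

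\emph{Case 2: $\lambda=\sqrt q$.}
Put $\theta=\theta_+$, so that $u\theta=\theta$. We show that $u$ generates a relatively compact group. If $\theta^2>0$, this holds because $\theta^\perp$ is negative definite.

If $\theta^2=0$, then $\theta$ is a fibre class of an invariant fibration. Proposition \ref{criterion}(ii) gives $\theta\cdot\mathcal R>0$. By \eqref{ram}, $\theta\cdot K_X<0$, so the generic fibre has genus $0$. Identify curves with vectors in $N$ by duality. Then $\theta^\perp$ is spanned by the components of fibres. These span finitely many rays, which $u^{-1}=f_*/\sqrt q$ permutes. Some power $u^r$ fixes each ray. It fixes each ray pointwise, because the ray either is nonisotropic or contains $\theta$. So $u^r$ is the identity on $\theta^\perp$. For $v\notin\theta^\perp$ it follows that $u^rv=v+c\theta$, and $(u^rv)^2=v^2$ gives $c=0$. Thus $u^r=1$.

Averaging an ample class over the compact closure of $\langle u\rangle$ gives an ample real class fixed by $u$. So the rational subspace $\ker((f^2)^*-q)$ meets the ample cone, and $f^2$ is polarized. This contradicts Lemma \ref{change}(a) and Proposition \ref{nopol}. Theorem \ref{C} is proved. \qed

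\section{Proofs of Theorems \ref{A} and \ref{B}}\label{end}

The data are defined over a finitely generated field, so we may work over $\C$.

\begin{proof}[Proof of Theorem \ref{A}]
The closures of $\{x_i:i\ge n\}$ stabilize to a closed set $Y$ with $f(Y)=Y$. The map $f$ permutes the $r$ irreducible components of $Y$. It does so cyclically, since a tail of the orbit is dense in $Y$. So, for each large $s$, the $f^r$-orbit of $x_s$ is a dense subset of one component $Y_s$.

If $Y_s\subset V$, then $x_{s+rn}\in V$ for all $n$. Otherwise this happens for only finitely many $n$. That is clear if $\dim Y_s\le1$. If $\dim Y_s=2$, it follows from Theorem \ref{C} applied to the normalization of $Y_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Theorem \ref{A} has the following consequence in dimension at most $2$. If an orbit returns infinitely often to a closed set of dimension at most $1$, then it does so along an infinite arithmetic progression, and so the closure of the orbit has dimension at most $1$.

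We may assume that the return set to $C$ is infinite. Applying this consequence in $X_i$, we see that the closure $Y_i$ of the $i$-th projection of the orbit has dimension at most $1$. Applying it again in $Y_i\times Y_j$, we see that the same holds for the projection to any two factors.

Let $Y\subset\prod Y_i$ be the closure of the orbit of $x$. A component of $Y$ of dimension at least $2$ would have a two-dimensional projection to some $Y_i\times Y_j$. Hence $\dim Y\le1$. Now apply Theorem \ref{A} to $f|_Y$ and $C\cap Y$.
\end{proof}

\end{document}
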